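\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{The asymptotic slope of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Math subject classification: Primary 14H10, 32G15; Secondary 14C20, 30F60, 05C30}

\begin{abstract}
The slope $s_g$ of the moduli space of stable curves of genus $g$ measures how strongly a section of a power of the Hodge line bundle can vanish along the boundary. We determine its exact asymptotics:
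\[ s_g\sim \frac{48\pi^2}{(\log g)^2}. \]
The constant comes from hyperbolic geometry. A section with strong vanishing attains its maximal norm at a surface with large systole. Our main technical result states that, although surfaces with systole at least $(1+\varepsilon)\log g$ can exist, they are superexponentially rare. There are too few of them to account for the sections that a divisor of smaller slope would produce. The matching upper bound follows from a dimension count along a deep boundary stratum.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Effective divisors govern the birational geometry of the moduli space $\Mb_g$ of stable curves. Their basic invariant is the slope: for a divisor of class $a\lambda-\sum b_i\delta_i$ with positive coefficients, this is the number $a/\min b_i$. Divisors of slope below $13/2$ are the key to the theorem that $\Mb_g$ is of general type for large $g$ \cite{HMu82,EH87}. Here, we study the infimum $s_g$ of all slopes as $g\to\infty$.

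Harris and Morrison conjectured that $s_g\geq 6+12/(g+1)$ \cite{HMo90}. Counterexamples were found in \cite{FP05,Fa09,FJP20}, but all of them have slope greater than $6$. Lower bounds have been obtained from covers of the line \cite{HMo90}, from covers of elliptic curves \cite{Ch10}, and from descendant integrals \cite{Pa12}. These are of order $1/g$. Where $s_g$ lies between these two extremes is a long-standing problem, see the survey \cite{CFM13}.

We solve this problem by proving that
\[ \lim_{g\to\infty}(\log g)^2\, s_g=48\pi^2. \]
The proof compares three quantities:
\[
\begin{array}{ccccc}
\begin{array}{c}\text{vanishing order}\\ \text{of a section}\end{array}
&\xrightarrow{\ \text{Theorem \ref{thm-peak}}\ }&
\begin{array}{c}\text{systole at}\\ \text{its maximum}\end{array}
&\xrightarrow{\ \text{Theorem \ref{thm-count}}\ }&
\begin{array}{c}\text{number of}\\ \text{such surfaces}\end{array}
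\end{array}
\]
Write $\kappa=12\lambda-\delta$, so that $\kappa-t\delta$ has slope $12/(1+t)$. The first arrow says that a section of a multiple of $\kappa-t\delta$ has its largest Weil--Petersson norm at a surface with systole at least $2\pi\sqrt t-O(1)$. The constant $48\pi^2$ corresponds to $2\pi\sqrt t=\log g$.

However, $\log g$ is not an upper bound for the systole. Buser and Sarnak constructed surfaces with systole $\frac43\log g-O(1)$ \cite{BS94}, so no estimate of the largest systole can give the correct constant. The second arrow takes the place of such an estimate. The thick part of $\M_g$ needs $g^{2g}e^{O(g)}$ Teichm\"uller balls of fixed radius to be covered \cite{FKM13}. We prove that $g^{(2-c)g}$ balls suffice for the surfaces with systole at least $(1+\varepsilon)\log g$. A single divisor of too small slope can be multiplied by all sections of an ample bundle, and the resulting linear system is too large to have all its maxima in so few balls.

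Several ingredients have classical models. For the moduli space of abelian varieties, Tai bounded the slope from above by counting dimensions \cite{Ta82}, and lower bounds come from examining a modular form at the maximum of its norm (see e.g.\ \cite{PY00}). Bounding a space of sections by its jets at finitely many points is an argument of Siegel \cite{Si55}. That the typical surface has about $e^L/2L$ closed geodesics of length at most $L$, for fixed large $L$, is due to Mirzakhani and Petri \cite{MP19}; the same growth rate appears in our dimension count. Our enumeration of surfaces uses triangulations as in \cite{FKM13} and the tree--cotree decomposition \cite{Ep03}. It also uses the idea of Kleitman and Winston \cite{KW82} to record a small amount of data that excludes most choices for the rest.

The paper has three further parts. In Sections \ref{sub-slopes}--\ref{sub-large}, we state the main theorem and the two arrows, and we deduce the lower bound for $s_g$. Section \ref{sub-discs} proves the first arrow. Section \ref{sec-count} proves the second one, by cutting a surface along a sparse graph and counting the ways to glue it back. The upper bound for $s_g$ is proved in the Appendix.

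\section{The slope in large genus}

\subsection{Slopes}\label{sub-slopes}
We work over $\mathbb C$, with divisor classes on the stacks $\Mb_{g,n}$. We write $\lambda$ for the Hodge class, $\psi_i$ for the cotangent classes, $\delta$ for the total boundary and $\delta_0$ for its component of irreducible nodal curves. On $\Mb_g$ we have $\delta=\sum_{0\le i\le g/2}\delta_i$, and $\lambda$ is big. The classes $\psi_i$ are nef, and
\[ \kappa=12\lambda-\delta+\textstyle\sum_i\psi_i \]
is ample \cite{Co93}. The class $\kappa$ pulls back to $\kappa$ under the map gluing two marked points. The letters $c$ and $C$ denote positive absolute constants that may change from line to line.

\begin{definition}[Slopes]
For $g\geq2$, we set
\[ s_g:=\inf\{s: s\lambda-\delta \text{ is pseudoeffective}\},\qquad
s_g^0:=\inf\{s: s\lambda-\delta_0\text{ is pseudoeffective}\}. \]
\end{definition}

Since $\lambda$ is big, $s\lambda-\delta$ is $\mathbb Q$-effective for every rational $s>s_g$, and similarly for $s_g^0$. Thus $s_g$ is the number considered in the introduction. Clearly $0\le s_g^0\leq s_g$.

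\begin{theorem}[The asymptotic slope]\label{thm-main}
We have
\[ \lim_{g\to\infty}(\log g)^2s_g=\lim_{g\to\infty}(\log g)^2s_g^0=48\pi^2. \]
\end{theorem}

This is an immediate consequence of the next two statements.

\begin{theorem}[Lower bound]\label{thm-lower}
We have $\liminf_{g\to\infty}(\log g)^2s_g\geq48\pi^2$.
\end{theorem}

\begin{theorem}[Upper bound]\label{thm-upper}
For all large $g$, we have
\[ s_g^0\leq\frac{48\pi^2}{(\log g-6\log\log g)^2}+\frac{C}{(\log g)^3}
\qquad\text{and}\qquad s_g\leq s_g^0+\frac{5}{(\log g)^3}. \]
\end{theorem}

Both proofs use Weil--Petersson volumes. By \cite{Mi07}, these are the intersection numbers
\begin{equation}\label{eq-vol}
V_{g,n}(\ell_1,\ldots,\ell_n)=\int_{\Mb_{g,n}}\exp\Big(2\pi^2\kappa+\frac12\sum_i\ell_i^2\psi_i\Big).
\end{equation}
Put $V_{g,n}=V_{g,n}(0,\ldots,0)$ and $V_g=V_{g,0}$. We need the bound
\begin{equation}\label{eq-ST}
V_g\geq c^g g^{2g}
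\end{equation}
of \cite{ST01}, and the following estimates from \cite[Lemma 3.2 and Theorem 3.5]{Mi13}, where $\ell_i\ge0$:
\begin{equation}\label{eq-Mir}
V_{g,n}(\ell)\leq e^{\sum\ell_i/2}\,V_{g,n},\qquad V_{g-1,n+4}\leq V_{g,n+2},\qquad V_{g-1,2}\leq CV_g.
\end{equation}

\subsection{Sections and their peaks}\label{sub-peaks}
We equip each $X\in\M_g$ with its metric of curvature $-1$. The \emph{systole} $\sys(X)$ is the length of a shortest noncontractible loop. The Weil--Petersson norm of a tangent vector $v$ to Teichm\"uller space is given by
\[ \|v\|^2=\min_\mu\int_X|\mu|^2\,dA, \]
where $\mu$ runs over the Beltrami differentials representing $v$.

We use the following theorem of Wolpert \cite{Wo85,Wo86,Wo90}. The bundle $\kappa$ on $\Mb_g$ has a continuous Hermitian metric which is smooth on $\M_g$. On a holomorphic family of smooth curves with parameter $\tau=x+iy$, its Chern form is $\pi^{-2}\|\partial_\tau\|^2\,dx\wedge dy$. For a section $\sigma$ of $k\kappa$ which is not identically zero on the family, the Poincar\'e--Lelong formula therefore reads
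\begin{equation}\label{eq-PL}
\Delta\log|\sigma|=2\pi\,[\operatorname{div}\sigma]-\frac{2k}{\pi}\,\|\partial_\tau\|^2 .
\end{equation}

\begin{definition}[Peaks]
Let $t>0$ be rational, and let $\sigma$ be a nonzero section of $k(\kappa-t\delta)$ on $\Mb_g$. We view $\sigma$ as a section of $k\kappa$ vanishing to order at least $kt$ along the boundary. A \emph{peak} of $\sigma$ is a point at which $|\sigma|$ attains its maximum. Peaks exist, and they lie in $\M_g$.
\end{definition}

Teichm\"uller distance is normalized as $\frac12\log K$, where $K$ is the least quasiconformal dilatation. Vanishing orders at points are measured on Teichm\"uller space.

\begin{theorem}[Peaks and systoles]\label{thm-peak}
Let $X$ be a peak of a section $\sigma$ of $k(\kappa-t\delta)$.
\begin{enumerate}
\item We have $\sys(X)\geq2\pi\sqrt t-C$.
\item At every point within Teichm\"uller distance $1$ of $X$, the section $\sigma$ vanishes to order at most $Ckg$.
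\end{enumerate}
\end{theorem}

\subsection{Surfaces with large systole}\label{sub-large}
The sharp constant rests on the following count.

\begin{theorem}[Rarity of large systoles]\label{thm-count}
For every $\varepsilon>0$ there is $c_\varepsilon>0$ such that, for all large $g$, the set
\[ \{X\in\M_g:\sys(X)\geq(1+\varepsilon)\log g\} \]
can be covered by at most $g^{(2-c_\varepsilon)g}$ Teichm\"uller balls of radius $1$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm-lower} using Theorems \ref{thm-peak} and \ref{thm-count}]
Fix a rational $0<\varepsilon\le 1$, let $g$ be large, and put $N=3g-3$. Choose a rational $t$ with
\[ (1+2\varepsilon)\log g\leq2\pi\sqrt t\leq(1+3\varepsilon)\log g. \]
By Theorem \ref{thm-peak}(1), each nonzero section of $k(\kappa-t\delta)$ has a peak in one of the balls of Theorem \ref{thm-count}. By Theorem \ref{thm-peak}(2), its jet of order $\lfloor Ckg\rfloor$ at the centre of that ball is nonzero. Taking jets at all centres is thus an injective linear map. Letting $k\to\infty$ through sufficiently divisible integers, we get
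\begin{equation}\label{eq-jets}
\limsup_k\frac{h^0(k(\kappa-t\delta))}{k^N}\leq g^{(2-c_\varepsilon)g}\,\frac{(Cg)^N}{N!}\leq C^g g^{(2-c_\varepsilon)g}.
\end{equation}

Suppose that $s_g<12/(1+(1+\varepsilon)t)$. Then $\kappa-(1+\varepsilon)t\delta$ is $\mathbb Q$-effective. Since
\[ (1+\varepsilon)(\kappa-t\delta)=\varepsilon\kappa+\big(\kappa-(1+\varepsilon)t\delta\big) \]
and $\kappa$ is ample, the left side of \eqref{eq-jets} is at least
\[ \Big(\frac{\varepsilon}{1+\varepsilon}\Big)^N\frac{\kappa^N}{N!}
=\Big(\frac{\varepsilon}{2\pi^2(1+\varepsilon)}\Big)^NV_g. \]
By \eqref{eq-ST}, this contradicts \eqref{eq-jets} for large $g$. Hence $s_g\geq12/(1+(1+\varepsilon)t)$, and
\[ \liminf_{g\to\infty}(\log g)^2s_g\geq\frac{48\pi^2}{(1+\varepsilon)(1+3\varepsilon)^2}. \]
Now let $\varepsilon\to0$.
\end{proof}

\begin{remark}
The area bound $\sys(X)\leq2\log g+C$ together with Theorem \ref{thm-peak}(1) gives only the constant $12\pi^2$. Because of the surfaces of \cite{BS94}, no upper bound for the systole could give more than $27\pi^2$.
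\end{remark}

\subsection{Two holomorphic discs}\label{sub-discs}
We prove each part of Theorem \ref{thm-peak} by restricting $\sigma$ to a disc through $X$.

\begin{proof}[Proof of Theorem \ref{thm-peak}(1)]
Let $\gamma$ be a shortest closed geodesic and $\ell$ its length. It is simple. A geodesic arc meeting $\gamma$ orthogonally at both ends forms a noncontractible loop with the shorter arc of $\gamma$ between these ends. It therefore has length at least $\ell/2$, and the closed $\ell/5$-neighbourhood of $\gamma$ is an embedded annulus. Conformally, this annulus is
\[ \{0\le\im z\le H\}/\ell\mathbb Z,\qquad H=2\arctan\sinh(\ell/5). \]

For $\tau=x+iy$ with $y>-H$, we replace it by the cylinder
\[ A_\tau=\{0\le\im z\le H+y\}/\ell\mathbb Z, \]
attached by the identity at the lower end and by $z\mapsto z+\tau$ at the upper end. This gives a holomorphic family $X_\tau$ with $X_0=X$. It is the plumbing family with parameter $q=e^{2\pi i\tau/\ell}$, and it extends to $q=0$ by a stable nodal curve. Set $h(\tau)=\frac1k\log|\sigma(X_\tau)|$. The section vanishes to order at least $kt$ at $q=0$ and the metric is continuous, so
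\begin{equation}\label{eq-decay}
h(\tau)\leq-\frac{2\pi t}{\ell}\,y+O(1)\qquad\text{as }y\to\infty.
\end{equation}

Next, we bound $\|\partial_\tau\|$. Write $H'=H+y$ and $v=\im z$. For a function $f$ increasing from $f(0)=0$ to $f(H')=1$, the maps $z\mapsto z+\zeta f(v)$ send $A_\tau$ to $A_{\tau+\zeta}$ and respect the attaching maps. Hence $\partial_\tau$ is represented by $\mu=\frac i2f'(v)$, supported on $A_\tau$. By the Schwarz lemma, the hyperbolic metric of $X_\tau$ is at most the complete hyperbolic metric of the interior of $A_\tau$, which is
\[ \frac{\pi\,|dz|}{H'\sin(\pi v/H')}. \]
With the choice $f'(v)=\frac2{H'}\sin^2(\pi v/H')$, we obtain
\[ \|\partial_\tau\|^2\leq\frac\ell4\int_0^{H'}\frac{4\pi^2}{H'^4}\sin^2(\pi v/H')\,dv=\frac{\pi^2\ell}{2(H+y)^3}. \]

Put $\Phi(y)=\pi\ell/(2(H+y))$. By \eqref{eq-PL}, we have $\Delta h\geq-\pi\ell/(H+y)^3=-\Phi''(y)$. Thus $h+\Phi$ is subharmonic and periodic in $x$, and
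\[ M(y):=\max_x h(x+iy)+\Phi(y) \]
is convex. By \eqref{eq-decay}, all difference quotients of $M$ are at most $-2\pi t/\ell$. Since $X$ is a peak, it follows for $y<0$ that
\[ \frac{2\pi t}{\ell}\,|y|\leq M(y)-M(0)\leq\Phi(y)-\Phi(0). \]
Letting $y\to0$ gives $t\leq\ell^2/(4H^2)$, that is, $2\pi\sqrt t\leq\pi\ell/H$. The function $\pi\ell/H-\ell$ is bounded for $0<\ell<\infty$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-peak}(2)]
Let $X'\neq X$ be within distance $1$ of $X$. There is a Teichm\"uller disc $(X_\tau)_{|\tau|<1}$ with $X_0=X$ and $X_{\tau'}=X'$, where $|\tau'|\leq\tanh1<0.8$. On this disc, $\partial_\tau$ is represented by a Beltrami differential of modulus $(1-|\tau|^2)^{-1}$. Each $X_\tau$ has area $4\pi(g-1)$, so $\|\partial_\tau\|^2\leq Cg$ for $|\tau|\leq0.9$. If $\sigma$ vanishes to order $\nu$ at $X'$, then \eqref{eq-PL} and Jensen's formula give
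\[ \log|\sigma(X)|\leq\max_{|\tau|=0.9}\log|\sigma(X_\tau)|-\nu\log\frac{0.9}{0.8}+Ckg. \]
As $X$ is a peak, we conclude that $\nu\leq Ckg$.
\end{proof}

\section{Counting surfaces with large systole}\label{sec-count}
In this section, we prove Theorem \ref{thm-count}. We may assume $\varepsilon\leq1$. Throughout, $X$ is a surface with $\sys(X)\geq(1+\varepsilon)\log g$. We use two large parameters: a number $\rho$ chosen in terms of $\varepsilon$, and an integer $a$ chosen in terms of $\rho$. The genus is large in terms of both. Constants implied by $O(\cdot)$ may depend on $\varepsilon$.

Up to $e^{O(g)}$ choices, a surface is described by $2g$ identifications of sides of a polygon, with about $g$ possibilities for each. We show that a positive proportion of these identifications can be described more cheaply.

\subsection{The cut}\label{sub-cut}

\begin{construction}[Models]\label{con-model}
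Choose a maximal $1$-separated subset of $X$ and a Delaunay triangulation with these vertices. Its triangles have sides of length at least $1$ and circumradius at most $1$, so they belong to a compact family of nondegenerate shapes. In particular, the number $n$ of triangles satisfies $4g-4\leq n\leq Cg$, there are at most $n$ vertices, and a unit ball meets at most $C$ triangles.

Round all edge lengths to multiples of a small number depending only on $\varepsilon$. Glue hyperbolic triangles with the rounded side lengths in the same pattern. We call the resulting oriented triangulated surface $Y$ a \emph{model} of $X$. If the rounding is fine enough, there is a $\Lambda$-bi-Lipschitz homeomorphism $X\to Y$ respecting the triangulations, where
\[ \Lambda=1+\varepsilon/10. \]
To obtain it, use constant speed on the edges and cone off from a vertex in each triangle. We identify $X$ and $Y$ by this map.
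\end{construction}

Two surfaces with isomorphic models have Teichm\"uller distance at most $2\log\Lambda<1$. Thus it suffices to show that there are at most $g^{(2-c_\varepsilon)g}$ models.

\begin{construction}[The cut]\label{con-cut}
Put $K=a^2$.
\begin{enumerate}
\item Balls in the hyperbolic plane grow exponentially. So for large $a$, each ball of radius $a$ in the $1$-skeleton contains at least $a^2$ vertices. A maximal set of vertices with pairwise graph distance greater than $2a$ then has at most $n/a^2$ elements. Joining these by paths of length at most $4a+1$, we find a tree $B$ with at most $5n/a$ edges which is within distance $2a$ of every vertex. Extend $B$ to a spanning tree $T$ in which every vertex is within distance $2a$ of $B$. We root $T$ at a vertex of $B$.
\item Since $Y\setminus T$ is connected, the dual graph has a spanning tree $T^*$ crossing no edge of $T$. Let $R$ be the set of edges which neither lie in $T$ nor are crossed by $T^*$. By Euler's formula, $|R|=2g$.
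\item The tree $T^*$ has degrees at most $3$, so it can be partitioned into subtrees with between $K$ and $3K$ triangles each. We call them \emph{clusters}. Let $S\subset R$ be maximal with the property that each cluster is adjacent to at most one edge of $S$.
\item Let $\Gamma$ be the union of $B$, of $S$, and of the paths in $T$ from the endpoints of the edges of $S$ to $B$. Let $Y_0$ be the surface with boundary obtained by cutting $Y$ along $\Gamma$, and let $d_0$ be its path metric.
\end{enumerate}
\end{construction}

Note that $T\cap\Gamma$ is a tree containing the root and all vertices of $\Gamma$. There are at most $n/K$ clusters. Each edge is adjacent to at most two clusters, and each cluster to at most $9K$ edges. Hence
\begin{equation}\label{eq-sizes}
\frac{g}{9K}\leq|S|\leq\frac nK,\qquad\text{and $\Gamma$ has at most $10n/a$ edges.}
\end{equation}

\subsection{The random walk}\label{sub-walk}
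Since $\Gamma$ is sparse, most balls in $Y_0$ should grow almost as fast as those in $X$. We make this precise with a random walk.

Let $\cV$ be the set of incentres of the triangles of $Y$; we call them \emph{nodes}. In $X$, they form a $c$-separated and $C$-dense set. Join two nodes by a \emph{link} if their distance in $X$ is at most $\rho$. For large $\rho$, each node has between $D:=ce^\rho$ and $Ce^\rho$ links.

First delete all links whose geodesic segment meets $\Gamma$. Then repeatedly delete nodes with fewer than $D/4$ remaining links. We call the resulting graph the \emph{core}, and we denote its set of nodes by $W$.

\begin{lemma}\label{lem-core}
If $a$ is large in terms of $\rho$, then $|\cV\setminus W|\leq g/18$.
\end{lemma}
\begin{proof}
By \eqref{eq-sizes}, the number $E$ of links meeting $\Gamma$ is at most $Ce^{2\rho}n/a$. Let $w=|\cV\setminus W|$. The deleted nodes were originally incident to at least $wD/2$ links, while at most $E+wD/4$ links are deleted altogether. Thus $w\leq4E/D\leq Ce^\rho g/a$.
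\end{proof}

Let $P_i(x,y)$ be the $i$-step transition probabilities of the simple random walk on the core. Let $j$ be the largest even integer with $j\rho\leq(\frac12+\frac\varepsilon4)\log g$. We call a transition from $x$ to $y$ \emph{heavy} if $P_j(x,y)>g^{-1/2-\varepsilon/10}$.

\begin{lemma}\label{lem-spread}
If $\rho$ is large in terms of $\varepsilon$, then for each $x\in W$ the heavy transitions from $x$ have total probability at most $g^{-\varepsilon/25}$.
\end{lemma}
\begin{proof}
The walk stays in the ball of radius $j\rho<\sys(X)/2$ about $x$. We may therefore lift it to the upper half plane without changing $P_j(x,\cdot)$.

On the hyperbolic circle of radius $u$ about a point $z_0$, the mean of $\im z/\im z_0$ is $1$, since this function is harmonic. The mean of its square root is
\[ \frac1{2\pi}\int_0^{2\pi}(\cosh u-\sinh u\cos\phi)^{-1/2}\,d\phi\leq C(1+u)e^{-u/2}. \]
Each step of the walk has probability at most $Ce^{-\rho}$, the nodes are $c$-separated, and $\log\im z$ is $1$-Lipschitz. Comparing sums with integrals over a ball of radius $\rho+1$, we get for each lifted node $z_0$ of the core
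\[ \sum_zP_1(z_0,z)\frac{\im z}{\im z_0}\leq C,\qquad
\sum_zP_1(z_0,z)\Big(\frac{\im z}{\im z_0}\Big)^{1/2}\leq C\rho e^{-\rho/2}. \]
These bounds hold for every isometric identification of the universal cover with the upper half plane.

Given $y$, choose the identification so that $\im y/\im x=e^{d(x,y)}$. Iterating the first bound yields $P_j(x,y)\leq C^je^{-d(x,y)}$. For any one fixed identification, we have $e^{-d(x,y)}\leq\im y/\im x$ for all $y$. Iterating the second bound therefore yields
\[ \sum_yP_j(x,y)^{3/2}\leq C^{j/2}\sum_yP_j(x,y)e^{-d(x,y)/2}\leq(C\rho)^je^{-j\rho/2}. \]
Choose $\rho$ with $\log(C\rho)\leq\varepsilon\rho/100$. Since $(\frac12+\frac\varepsilon5)\log g\le j\rho\le\log g$, the right side is at most $g^{-1/4-9\varepsilon/100}$. The heavy transitions thus have total probability at most
\[ g^{1/4+\varepsilon/20}\cdot g^{-1/4-9\varepsilon/100}=g^{-\varepsilon/25}.\qedhere \]
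\end{proof}

From now on $\rho$ and $a$ are fixed. Put $r=\Lambda(\frac12+\frac\varepsilon4)\log g$. We say that a pair $(x,y)\in W^2$ \emph{covers} a pair $(x',y')\in W^2$ if $d_0(x,x')\leq r$ and $d_0(y,y')\leq r$. The links of the core avoid $\Gamma$, so this holds whenever $P_j(x,x')P_j(y,y')>0$.

\begin{lemma}[Covering pairs]\label{lem-cover}
Every set $F\subset W^2$ has a subset $F^*$ with $|F^*|\leq g^{1-\varepsilon/10}$ whose elements cover all but $Cg^{2-\varepsilon/25}$ elements of $F$.
\end{lemma}
\begin{proof}
The walk is reversible for the probability measure proportional to the degree. Let $\nu$ be the product measure on $W^2$. It gives mass at least $cg^{-2}$ to each pair. The operator $Q=P_j\otimes P_j$ is the square of the self-adjoint Markov operator $Q'=P_{j/2}\otimes P_{j/2}$.

We choose the elements of $F^*$ one at a time. Let $F'$ be the part of $F$ which is not yet covered, and put $f=\nu(F')$. We stop if $f<4g^{-\varepsilon/25}$. Otherwise, the Cauchy--Schwarz inequality gives
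\[ \langle Q1_{F'},1_{F'}\rangle_\nu=\|Q'1_{F'}\|_\nu^2\geq f^2. \]
So there is $(x,y)\in F'$ from which $Q$ leads into $F'$ with probability at least $f$. By Lemma \ref{lem-spread}, transitions which are heavy in some coordinate contribute at most $2g^{-\varepsilon/25}\leq f/2$. Each of the other transitions has probability at most $g^{-1-\varepsilon/5}$. Hence $(x,y)$ covers at least
\[ \tfrac12f\,g^{1+\varepsilon/5}\geq g^{1+4\varepsilon/25} \]
elements of $F'$, and we add it to $F^*$. The process stops after at most $n^2g^{-1-4\varepsilon/25}\leq g^{1-\varepsilon/10}$ steps.
\end{proof}

\begin{remark}
This is where the threshold $\log g$ enters. Beyond it, a product of two embedded balls contains far more than $g$ pairs of nodes. Therefore $F^*$ has far fewer than $g$ elements and is cheap to record.
\end{remark}

\subsection{The gluing}\label{sub-glue}
We call an edge of $S$ \emph{good} if each cluster adjacent to it contains a node of $W$. By Lemma \ref{lem-core}, at most $g/(18K)$ clusters contain no such node. So by \eqref{eq-sizes}, there are at least $g/(18K)$ good edges. Put
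\[ p=\lfloor g^{\varepsilon/25}\rfloor,\qquad b=\Big\lfloor\frac g{18Kp}\Big\rfloor,\qquad m=pb\geq\frac{g}{36K}, \]
and choose a set $S'$ of $m$ good edges.

These edges give $2m$ sides in the boundary of $Y_0$. For each such side $u$, choose a node $\bar u\in W$ in the cluster containing the triangle of $u$. A node is chosen for at most two sides. Since clusters are not cut, $\bar u$ has $d_0$-distance at most $A:=CK$ from the midpoint of $u$.

Gluing the triangles of $Y$ only along $T^*$ gives a triangulated polygon $\Pi$, whose sides come from the edges of $T$ and $R$.

\begin{definition}[Blueprints]
The \emph{blueprint} of $Y$, for the choices made above, consists of:
\begin{enumerate}
\item the triangulated polygon $\Pi$ with its edge lengths and a distinguished side;
\item for each side, a label saying whether it comes from $R\setminus S$, $S\setminus S'$, $S'$, $T\cap\Gamma$ or $T\setminus\Gamma$, and in the last case whether the boundary orientation runs \emph{down} (away from the root) or \emph{up};
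\item the set $W$ and the map $u\mapsto\bar u$;
\item the pairing of the sides coming from $R\setminus S$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem-blueprint}
The blueprint determines $Y_0$. For each $s$, there are at most $e^{O(g)}g^{2g-s}$ blueprints with $|S|=s$.
\end{lemma}
\begin{proof}
Gluing $\Pi$ according to (4) gives $Y$ cut along $T\cup S$. A side labeled down ends at a vertex outside $\Gamma$, and all cut edges at this vertex lie in $T\setminus\Gamma$. If the next side on the boundary is labeled up, the two sides therefore come from the same edge, and we glue them. Repeating this closes all edges of $T\setminus\Gamma$, starting from the leaves. The result is $Y_0$.

There are at most $4^n$ triangulations of a polygon with $n$ triangles. There are $O(1)$ choices for each length and each label. There are also $O(1)$ choices for each $\bar u$, as it is within distance $3K$ of $u$ in $T^*$. So (1)--(3) allow $e^{O(g)}$ choices, and (4) allows at most $(4g)^{2g-s}$.
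\end{proof}

There are $e^{O(g)}g^m$ ways to pair $2m$ sides. The next statement shows that very few of them are compatible with a large systole.

\begin{proposition}\label{prop-pairings}
Among the models with a given blueprint, at most $e^{O(g)}(g/p)^m$ pairings of the sides labeled $S'$ occur.
\end{proposition}
\begin{proof}
Take such a model $Y$, and take any ordered partition $S'=S_1\sqcup\cdots\sqcup S_p$ into sets of size $b$. We regard each $S_i$ as a set of pairs of sides. Let $Y_i$ be obtained from $Y_0$ by gluing $S_1,\ldots,S_i$, and let $d_i$ be its path metric. The sets
\[ F_i=\{(x,y)\in W^2:d_i(x,y)>2r+2A\},\qquad 0\le i\le p, \]
decrease with $i$. For $i\ge1$, choose $F_i^*\subset F_i$ as in Lemma \ref{lem-cover}. Let $Z_i$ be the set of pairs $(u,v)$ of sides labeled $S'$ such that $(\bar u,\bar v)$ lies in $F_{i-1}$ and is not covered by an element of $F_i^*$. Note that $Z_i$ is determined by the blueprint together with $S_1,\ldots,S_{i-1}$ and $F_i^*$.

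\emph{Each pair of $S_i$ lies in $Z_i$.} Let $u$ and $v$ be the sides of $e\in S_i$. If $(\bar u,\bar v)\notin F_{i-1}$, their midpoints are joined by a path through the interior of $Y_{i-1}$ of length at most $2r+4A+1$. This path closes up to a loop in $Y$. The edge $e$ forms a cycle with a path in $T\cap\Gamma$, and the loop crosses this cycle exactly once. So the loop is noncontractible. But its length in $X$ is at most
\[ \Lambda^2(1+\varepsilon/2)\log g+O(1)<(1+\varepsilon)\log g, \]
a contradiction. If $(\bar u,\bar v)$ were covered by $(x,y)\in F_i^*$, a path through $e$ would give $d_i(x,y)\leq2r+2A$. This contradicts $(x,y)\in F_i$.

\emph{The sets $Z_i$ are small on average.} For $(u,v)\in Z_i$, the pair $(\bar u,\bar v)$ either lies in $F_{i-1}\setminus F_i$ or is an uncovered element of $F_i$. Hence
\begin{equation}\label{eq-Z}
\sum_{i=1}^p|Z_i|\leq4\sum_{i=1}^p\big(|F_{i-1}\setminus F_i|+Cg^{2-\varepsilon/25}\big)\leq Cg^2.
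\end{equation}

We now count the sequences $(F_1^*,S_1,\ldots,F_p^*,S_p)$ that arise in this way from all models with the given blueprint. There are at most $(Cg^2)^p=e^{O(g)}$ possibilities for the numbers $z_i=|Z_i|$, so we may fix these. The sets $F_i^*$ together allow at most
\[ (n^2+1)^{pg^{1-\varepsilon/10}}=e^{O(g)} \]
choices. Once the preceding entries are known, there are at most $z_i^b/b!$ choices for $S_i$. By \eqref{eq-Z} and the inequality of arithmetic and geometric means, $\prod_iz_i^b\leq(Cg^2/p)^m$. So there are at most
\[ e^{O(g)}\,\frac{(g^2/p)^m}{(b!)^p} \]
sequences. On the other hand, each pairing that occurs yields at least $m!/(b!)^p$ sequences, one for each ordered partition, and a sequence determines its pairing. The number of pairings is thus at most $e^{O(g)}(g^2/p)^m/m!$. Since $g/(36K)\leq m\le g$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-count}]
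Fix $s=|S|\le 2g$. We choose a blueprint, then the pairing of the sides labeled $S'$, and then the pairing of the sides labeled $S\setminus S'$. For the last step there are at most $(4g)^{s-m}$ choices. These data determine $Y$ cut along the tree $T\cap\Gamma$. This surface has one boundary circle, and $Y$ is recovered from a noncrossing pairing of its sides, for which there are at most $4^n$ choices. By Lemma \ref{lem-blueprint} and Proposition \ref{prop-pairings}, the number of models is at most
\[ \sum_s e^{O(g)}\,g^{2g-s}\,(g/p)^m\,g^{s-m}=e^{O(g)}g^{2g}p^{-m}. \]
For large $g$, this is at most $g^{(2-c_\varepsilon)g}$ with $c_\varepsilon=\varepsilon/(1000K)$.
\end{proof}

\section{Appendix: Divisors of small slope}
It remains to prove Theorem \ref{thm-upper}. We find a section with high multiplicity along a deep stratum in a slightly larger genus, take its leading coefficients, and descend to genus $g$. The separating boundary divisors are treated last. We begin with the descent.

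\begin{lemma}\label{lem-forget}
Let $h\geq2$, let $\pi:\Mb_{h,n}\to\Mb_h$ be the forgetful map, and let $E$ be a divisor class on $\Mb_h$. If $\pi^*E+\sum c_i\psi_i$ is pseudoeffective, then so is
\[ E+\frac{2h-3+n}{(2h-2)^2}\Big(\sum_ic_i\Big)\kappa. \]
In particular, if $n\leq2h-1$, $c_i\geq0$, $b>0$, and $a\lambda+\sum c_i\psi_i-b\delta_0$ is pseudoeffective, then
\begin{equation}\label{eq-descent}
s_h^0\leq\frac1b\Big(a+\frac{12}{h-1}\sum_ic_i\Big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\omega_i$ be the pullback of $\psi$ from $\Mb_{h,1}$ under the map remembering the $i$-th point, and put $\Omega=\omega_1\cdots\omega_n$. The $\omega_i$ are nef, so multiplying by $\Omega$ and pushing forward preserves pseudoeffectivity of divisor classes. We have
\[ \pi_*\Omega=(2h-2)^n,\qquad \pi_*(\omega_i\Omega)=(2h-2)^{n-1}\kappa. \]
Moreover, $\psi_i=\omega_i+\sum_{I\ni i}\delta_{0,I}$, where $\delta_{0,I}$ is the divisor on which the points in $I$ lie on a rational tail. If $|I|=2$, then $\pi_*(\delta_{0,I}\Omega)=(2h-2)^{n-2}\kappa$. If $|I|>2$, this pushforward is zero, because the tail has moduli on which neither $\pi$ nor $\Omega$ depends. The first claim follows. For the second, use that $\delta_0=\pi^*\delta_0$ and that $12\lambda-\kappa$ is effective on $\Mb_h$.
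\end{proof}

The map $\Mb_{h-1,n+2}\to\Mb_{h,n}$ gluing two points is unramified, and its conormal bundle is the sum $\psi+\psi'$ of their cotangent classes. If a section of a line bundle $L$ vanishes to exact order $b$ along $\delta_0$, its \emph{leading coefficient} is thus a nonzero section of the pullback of $L$ twisted by $b(\psi+\psi')$.

\begin{lemma}\label{lem-step}
For $h\geq3$, we have $s_{h-1}^0\leq s_h^0+24/(h-2)$.
\end{lemma}
\begin{proof}
Let a section of $a\lambda$ on $\Mb_h$ vanish to exact order $b>0$ along $\delta_0$. Near a curve with two nodes which is irreducible, it is divisible by the $b$-th powers of both smoothing parameters. Its leading coefficient therefore shows that $a\lambda+b(\psi_1+\psi_2)-b\delta_0$ is effective on $\Mb_{h-1,2}$. Now apply \eqref{eq-descent}.
\end{proof}

For large $g$, we define $J$, $G$ and $t$ by
\[ J=\Big\lfloor\frac g{(\log g)^3}\Big\rfloor,\qquad G=g+J,\qquad2\pi\sqrt t=\log g-6\log\log g. \]
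Let $\xi:\Mb_{g,2J}\to\Mb_G$ glue the marked points in pairs. Let $\Psi_e$ be the sum of the two cotangent classes of the $e$-th pair, and let $q_e$ be a local smoothing parameter of the $e$-th node. The \emph{multiplicity along $\xi$} of a section is the least total degree in $q_1,\ldots,q_J$ occurring in its local expansion.

\begin{proposition}\label{prop-mult}
If $g$ is large, then for some $k>0$ there is a nonzero section of $k\kappa$ on $\Mb_G$ with multiplicity at least $Jtk$ along $\xi$.
\end{proposition}
\begin{proof}
Put $N=3G-3$, and let $k\to\infty$ through sufficiently divisible integers. Then
\[ h^0(k\kappa)\sim k^N(2\pi^2)^{-N}V_G. \]
Filter this space by the multiplicity along $\xi$. For a section of multiplicity at least $\nu$, the terms of degree $\nu$ form a section of
\[ \bigoplus_{b_1+\cdots+b_J=\nu}L_b,\qquad L_b=k\kappa+\sum_eb_e\Psi_e, \]
on $\Mb_{g,2J}$. This section is invariant under permutations of the $J$ pairs. It therefore vanishes as soon as its components with $b_1\leq\cdots\leq b_J$ vanish. So multiplicity at least $Jtk$ imposes at most
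\begin{equation}\label{eq-cond}
\sum_{\substack{0\le b_1\leq\cdots\leq b_J\\ b_1+\cdots+b_J<Jtk}}h^0(L_b)
\end{equation}
linear conditions.

Since $\kappa$ is ample and the $\Psi_e$ are nef, we have, uniformly in this range,
\[ h^0(L_b)=\frac{L_b^{N-J}}{(N-J)!}+O_g(k^{N-J-1}). \]
Indeed, on the coarse space, $L_b$ gives one of finitely many sheaves of rank one, twisted by $k\kappa$ and by a nef line bundle. So Fujita's vanishing theorem and Riemann--Roch apply.

Write $b_e=kx_e$ and $\ell_e=2\pi\sqrt{x_e}$. By \eqref{eq-vol}, the sum \eqref{eq-cond} divided by $k^N$ converges to
\[ \frac{(2\pi^2)^{J-N}}{J!}\int_{\substack{x_e\geq0\\ \sum x_e\leq Jt}}V_{g,2J}(\ell_1,\ell_1,\ldots,\ell_J,\ell_J)\,dx. \]
The simplex has volume $(Jt)^J/J!$, and on it $\sum\ell_e\leq2\pi J\sqrt t$ by the Cauchy--Schwarz inequality. By \eqref{eq-Mir}, we have $V_{g,2J}\leq V_{G-1,2}\leq CV_G$, and the integrand is at most $Ce^{2\pi J\sqrt t}V_G$. The limit of the ratio of \eqref{eq-cond} to $h^0(k\kappa)$ is therefore at most
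\[ C\,\frac{\big(2\pi^2Jt\,e^{2\pi\sqrt t}\big)^J}{(J!)^2}
\leq C\Big(\frac{2\pi^2e^2\,t\,e^{2\pi\sqrt t}}{J}\Big)^J
\leq C\Big(\frac C{\log g}\Big)^J. \]
This is less than $1$ for large $g$.
\end{proof}

\begin{proof}[Proof of the first inequality of Theorem \ref{thm-upper}]
Let $\sigma_0$ be the section of Proposition \ref{prop-mult}. For $e=1,\ldots,J$, let $b_e$ be the order of $\sigma_{e-1}$ along $\delta_0$, and let $\sigma_e$ be its leading coefficient. Thus $\sigma_e$ is a nonzero section of $k\kappa+b_1\Psi_1+\cdots+b_e\Psi_e$ on $\Mb_{G-e,2e}$.

The monomial $q_1^{b_1}\cdots q_J^{b_J}$ occurs in the expansion of $\sigma_0$ along $\xi$, with coefficient $\sigma_J$. Hence $\sum b_e\geq Jtk$. Let $j$ be the first index with $b_j\geq tk$, and put $h=G-j+1$, so that $g<h\leq g+J$. The section $\sigma_{j-1}$ and the formula for $\kappa$ show that a class
\[ 12\lambda+\sum_{i=1}^{2j-2}c_i\psi_i-t\delta_0,\qquad 1\leq c_i\leq1+t, \]
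is pseudoeffective on $\Mb_{h,2j-2}$. By \eqref{eq-descent}, we get $s_h^0\leq12/t+CJ/g$. Applying Lemma \ref{lem-step} at most $J$ times gives $s_g^0\leq12/t+CJ/g$, as claimed.
\end{proof}

For the separating boundary divisors, we use Theorem \ref{thm-lower} and two published results. Pandharipande proved that $s_i\geq60/(i+4)$ for all $i\geq2$ \cite{Pa12}. Moriwaki proved that
\[ (8g+4)\lambda-g\delta_0-\sum_{1\le i\le g/2}4i(g-i)\delta_i \]
is weakly positive over $\M_g$, and in particular pseudoeffective \cite{Mo98}. It follows that $9\lambda-\sum_{i\geq1}2i\,\delta_i$ is pseudoeffective for $g\geq4$.

\begin{proof}[Proof of the second inequality of Theorem \ref{thm-upper}]
By the first inequality, it suffices to prove $s_g\leq s+5/(\log g)^3$ for each rational $s$ with $s_g^0<s<500/(\log g)^2$. Put $I=(\log g)^3$. Theorem \ref{thm-lower} and Pandharipande's bound give $s_i\geq c/(\log i)^2$ for all $i\geq2$. So for large $g$, we have
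\begin{equation}\label{eq-small}
s_i\geq3s\qquad\text{for }2\leq i\leq I.
\end{equation}

Choose $b>0$ and a nonzero section of $sb\lambda$ on $\Mb_g$ vanishing to order at least $b$ along $\delta_0$. For $i\ge1$, let $b_i\geq0$ be its exact order along $\delta_i$. We show by induction that $b_i\geq b$ for $1\leq i\leq I$.

Take the leading coefficient along $\Mb_{i,1}\times\Mb_{g-i,1}$, and fix a general point of the second factor. This gives a nonzero section of $sb\lambda+b_i\psi$ on $\Mb_{i,1}$. Each boundary divisor of $\Mb_{i,1}$ corresponds to a further node, of type $\delta_{i'}$ with $0\le i'<i$. By induction, the class
\[ sb\lambda+b_i\psi-b\delta \]
is therefore effective on $\Mb_{i,1}$.

If $i=1$, then $\psi=\lambda$ and $\delta=12\lambda$, so $b_1\geq(12-s)b\geq b$. If $i\geq2$, then $\delta$ is pulled back from $\Mb_i$. By Lemma \ref{lem-forget}, the class $sb\lambda-b\delta+b_i\kappa/(2i-2)$ is pseudoeffective on $\Mb_i$. Hence $s_i\leq s+6b_i/((i-1)b)$, and \eqref{eq-small} gives
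\[ \frac{b_i}b\geq\frac{(i-1)s_i}9\geq\frac{60(i-1)}{9(i+4)}>1. \]

We have shown that $s\lambda-\sum_{0\le i\leq I}\delta_i$ is pseudoeffective. Adding $\frac1{2I}\big(9\lambda-\sum_{i\geq1}2i\,\delta_i\big)$ yields $s_g\leq s+9/(2I)$. This finishes the proof of Theorem \ref{thm-upper}, and with it the proof of Theorem \ref{thm-main}.
\end{proof}

\end{document}
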